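\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\MCP}{{\sf MCP}}
\renewcommand{\d}{{\rm d}}

\title{Lagrangian flows and rectifiability of metric measure spaces}
\author{Claude}
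\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse of the Crippa--De Lellis estimate. On an arbitrary metric measure space, Lusin bi-Lipschitz flows in $j$ independent directions split off, piece by piece, a factor $\R^j$ from both the distance and the measure. If the space has Cheeger charts and the velocities span its tangent bundle, the space is rectifiable. Under a Poincar\'e inequality an estimate forward in time is enough. As a consequence, Busemann convex $\MCP(K,N)$ spaces, collapsed or not, are rectifiable and have constant dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

One of the oldest ways of producing coordinates on a manifold is to follow vector fields. If $b_1,\dots,b_n$ are smooth and form a basis at a point $x$, their flows $F^1,\dots,F^n$ give the chart
\begin{equation}\label{eq:second}
(t_1,\dots,t_n)\mapsto F^n_{t_n}\circ\cdots\circ F^1_{t_1}(x).
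\end{equation}
Flows exist far beyond the smooth setting. DiPerna and Lions \cite{DL} built them for Sobolev vector fields on $\R^n$ by solving the continuity equation
\begin{equation}\label{eq:ce}
\partial_t\mu_t+\nabla\cdot(b_t\mu_t)=0.
\end{equation}
Crippa and De Lellis \cite{CDL}, following \cite{ALM}, proved that for $W^{1,p}$ fields with $p>1$ these flows are \emph{Lusin-Lipschitz}: they become Lipschitz once a set of small measure is removed.

Gigli and Han \cite{GH} showed that \eqref{eq:ce} has a meaning on every metric measure space $(X,\sfd,\mm)$, and that its solutions of bounded density are the absolutely continuous curves of bounded density in the Wasserstein space. They also pointed out that in this generality there is no flow to follow. Flows were obtained by Ambrosio and Trevisan \cite{AT} under additional assumptions, which hold on $\RCD(K,N)$ spaces. Their Lusin-type regularity on these spaces was established in \cite{BS,BDS}, and Bru\'e and Semola used it to extend the Colding--Naber theorem \cite{CN} on the constancy of the dimension. By then $\RCD(K,N)$ spaces were known to be rectifiable, thanks to Mondino and Naber \cite{MN}.

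Many spaces with a good first order calculus are not rectifiable, for instance the Heisenberg group and Laakso's spaces \cite{Laakso}. So it is natural to ask how much geometry a regularity theory for flows really needs.

\bigskip

We show here that it needs rectifiability. More precisely:
\begin{itemize}
\item[i)] On any metric measure space, a set which carries Lusin bi-Lipschitz flows in $j$ independent directions is made of pieces of products $\R^j\times Z$, as regards both the distance and the measure (Theorem \ref{thm:box}).
\item[ii)] If the set lies in a Cheeger chart of dimension $j$, then it is $j$-rectifiable (Theorem \ref{thm:rect}).
\item[iii)] On doubling spaces with a Poincar\'e inequality, rectifiability also follows from semiflows which are Lusin-Lipschitz only forward in time, if their velocities span positively (Theorem \ref{thm:forward}).
\end{itemize}
None of these statements assumes a curvature bound or infinitesimal Hilbertianity. Nor do they assume anything on tangent cones or on the density ratios $\mm(B_r(x))/r^j$. This last point separates them from the closest criterion we know, due to Bate and Li \cite{BL}. There $j$ independent families of curves give rectifiability provided the $j$-dimensional densities are positive and finite. Independent families of curves exist in the Heisenberg group too. We replace the hypothesis on densities by the Lipschitz dependence of the curves on their initial point.

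\bigskip

Let us describe the proofs. Formula \eqref{eq:second} suggests that through a typical point there passes a $j$-dimensional leaf. The first difficulty is that the maps involved are regular only on measurable sets. Their behaviour for small $t_i$ is therefore not governed by the velocities at $t_i=0$, and a composition fixed in advance has no reason to be nondegenerate. We add one flow at a time, choosing it transversal to the leaves already built. An implicit function argument and a disintegration then give (i).

The main issue is that there may be uncountably many leaves. This does happen in a product $\R^j\times Z$, and the factor $Z$ is invisible to Sobolev functions if it contains no nonconstant rectifiable curves. In a Cheeger chart of dimension $j$, however, Lipschitz functions of the $Z$ variable have zero differential. A lacunary sum of such functions contradicts differentiability unless the measure on $Z$ is purely atomic, and this proves (ii). Lacunary sums of this kind are a standard source of non-differentiable functions, and we borrow the idea from Bate \cite{Bate}.

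If the flows may bring trajectories together, this product structure is not available. For (iii) we use instead the fact that in a chart $\varphi$ of dimension $n$ every form $\eta\,\d\varphi^1\wedge\cdots\wedge\d\varphi^n$ is closed. By Stokes' theorem, its integral over the leaf through $y$ is a function of $y$ with a small gradient. The Poincar\'e inequality makes this function almost constant, and it follows that $\varphi$ separates nearby points.

\bigskip

We end with two examples. The first concerns flows of vector fields, and shows that our hypotheses cannot be dropped. The second concerns geodesics: an $\MCP(K,N)$ space whose geodesic contractions are Lusin-Lipschitz is rectifiable and has constant dimension. This covers all Busemann convex $\MCP(K,N)$ spaces, which Fujioka and Tashiro \cite{FT} studied under geodesic completeness or non-collapsing. For the stronger hypotheses $\CD$ and ${\rm CAT}$ see \cite{KK}, and for Busemann concave spaces see \cite{HY}.

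The rectifiability of general $\CD(K,N)$ spaces remains open, and we do not settle it. It is known when the upper $N$-density is finite \cite{Li}, and when tangents are unique and suitable density bounds hold \cite{MMR,MR}. Our criteria need neither assumption, but we do not know whether every $\CD(K,N)$ space carries the flows that they require.

\section{Preliminaries}

\subsection{Metric measure spaces and Lusin-Lipschitz maps}

Throughout, $(X,\sfd)$ is complete and separable, and $\mm$ is a Borel measure which is finite on bounded sets. The space $\R^j$ carries the Lebesgue measure $\LL^j$. Products carry the sum of the distances and the product measure. We write $\Lip(f)$ for the Lipschitz constant of $f$ and put
\[
\lip(f)(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{\sfd(x,y)},
\]
with value $0$ at isolated points. Lipschitz maps with values in $\R^j$ will be extended to the whole space by McShane's lemma whenever convenient.

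\begin{definition}[Lusin-Lipschitz maps]
A Borel map defined on a Borel set $A\subset X$ is \emph{Lusin-Lipschitz} if $\mm$-almost all of $A$ is covered by countably many Borel sets on each of which the map is Lipschitz. \emph{Lusin bi-Lipschitz} maps are defined in the same way.
\end{definition}

\begin{definition}[Measured embeddings and rectifiable sets]
Let $K\subset X$ be compact and let $(Y,\sfd_Y,\nn)$ be a metric measure space. A map $T:K\to Y$ is a \emph{measured embedding} if it is bi-Lipschitz and the measures $T_\sharp(\mm|_K)$ and $\nn|_{T(K)}$ have the same null sets.

A Borel set $U\subset X$ is \emph{$n$-rectifiable} if almost all of it is covered by countably many compact sets which admit a measured embedding into $\R^n$. In particular $\mm|_U\ll\mathcal H^n$.
\end{definition}

The class of measured embeddings is stable under restriction to compact sets, inversion, composition, and product with the identity of $\R^l$. We shall often use the following remark.

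\begin{remark}\label{re:pieces}
Let $T:A\to Y$ be Lusin bi-Lipschitz with $T_\sharp(\mm|_A)\ll\nn$. Then almost all of $A$ is covered by countably many compact sets on which $T$ is a measured embedding.

Indeed, let $T$ be bi-Lipschitz on a compact set $K$ and write $T_\sharp(\mm|_K)=\theta\nn$. The set $K\cap T^{-1}(\{\theta>0\})$ has full measure in $K$, and $T$ is a measured embedding on each of its compact subsets.
\end{remark}

We recall the metric form of Rademacher's theorem \cite{Kirchheim}, \cite[Theorem 3.5]{AK}. Let $(x_i)$ be dense in $X$, let $P\subset\R^j$ be compact and let $g:P\to X$ be Lipschitz. Put $g_i:=\sfd(g(\cdot),x_i)$. Then for a.e.\ $p\in P$ all the $g_i$ are differentiable at $p$ and
\begin{equation}\label{eq:md}
\sfd(g(q),g(p))=\sup_i|Dg_i(p)(q-p)|+o(|q-p|),\qquad P\ni q\to p.
\end{equation}

\subsection{Charts and PI spaces}

\begin{definition}[Charts]
Let $U\subset X$ be Borel and let $\varphi:X\to\R^n$ be Lipschitz, with $n\ge1$. The pair $(U,\varphi)$ is a \emph{chart of dimension $n$} if for every Lipschitz $f:X\to\R$ and a.e.\ $x\in U$ there is a unique $\d f(x)\in\R^n$ such that
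\begin{equation}\label{eq:diff}
f(y)-f(x)=\d f(x)\cdot(\varphi(y)-\varphi(x))+o(\sfd(x,y)).
\end{equation}
\end{definition}

Uniqueness for $f=0$ says that at a.e.\ $x\in U$ we have
\begin{equation}\label{eq:nondeg}
\lip(\xi\cdot\varphi)(x)>0\qquad\text{for every }\xi\in\R^n\setminus\{0\}.
\end{equation}

We call $X$ a \emph{PI space} if it is connected and not a point, $\mm$ has full support, and there is $q<\infty$ with the following property. For every $R$ there are $C,\lambda\geq 1$ such that each ball $B$ of radius $r\le R$ satisfies $\mm(2B)\le C\mm(B)$ and
\[
\frac1{\mm(B)}\int_B|u-u_B|\,\d\mm\le Cr\Big(\frac1{\mm(\lambda B)}\int_{\lambda B}\beta^q\,\d\mm\Big)^{1/q}
\]
whenever $\beta$ is an upper gradient of the continuous function $u$. Here $u_B$ is the mean of $u$ on $B$.

Besides the Lebesgue differentiation theorem, we need three facts about PI spaces.
\begin{itemize}
\item[(P1)] Almost all of $X$ is covered by countably many charts \cite[Theorem 4.38]{Cheeger}.
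\item[(P2)] Nearby points $x,y$ are joined by a curve of length at most $C\sfd(x,y)$ \cite[Theorem 17.1]{Cheeger}.
\item[(P3)] Every chart $(U,\varphi)$ of dimension $n$ satisfies $\varphi_\sharp(\mm|_U)\ll\LL^n$ \cite{DMR}.
\end{itemize}
They are not used in Section \ref{se:box}.

\subsection{Flows and their rank}

A solution of the continuity equation in the sense of \cite{GH} is represented by a measure on absolutely continuous curves \cite{Lisini}. We are interested in the case where each curve is determined by its starting point. The quantitative bounds on density and speed imposed in \cite{GH} can be weakened as follows.

\begin{definition}[Flows]
A \emph{flow} is a Borel map $F:[0,1]\times A\to X$, with $A\subset X$ Borel, such that:
\begin{itemize}
\item[i)] for a.e.\ $x\in A$ the curve $t\mapsto F_t(x)$ is absolutely continuous and starts at $x$;
\item[ii)] $(F_t)_\sharp(\mm|_A)\ll\mm$ for every $t$.
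\end{itemize}
The flow is \emph{Lusin bi-Lipschitz} if each map $F_t$ is. No uniformity in $t$ is required.
\end{definition}

\begin{definition}[Rank]\label{def:rank}
Let $\FF$ be a countable family of flows and let $U\subset X$ be Borel. We say that $\FF$ has \emph{rank at least $j$ on $U$} if there is a Lipschitz map $\varphi:X\to\R^j$ with the following property. For every Borel $E\subset U$ with $\mm(E)>0$ and every Borel $\xi:E\to\R^j\setminus\{0\}$, there is $F\in\FF$ such that the set
\[
\big\{(t,x):\ F_t(x)\in E,\ \ \xi(F_t(x))\cdot\partial_t\varphi(F_t(x))\ne0\big\}
\]
has positive measure.
\end{definition}

In words, no nonzero one-form $\xi\cdot\d\varphi$ annihilates all the velocities. When $(U,\varphi)$ is a chart, this says that the velocities span the tangent bundle over $U$.

\section{The flow box theorem}\label{se:box}

\subsection{Joint regularity in time and space}

We first show that regularity at each fixed time is automatically joint regularity. The density argument is the one used in Stepanov's theorem on approximate partial derivatives \cite[3.1.4]{Federer}. It involves only the time variable, so no doubling condition is needed.

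\begin{lemma}\label{le:joint}
Let $F:[0,1]\times A\to X$ be a Lusin bi-Lipschitz flow. Then almost all of $[0,1]\times A$ is covered by countably many compact sets on which
\[
\hat F(t,x):=(t,F_t(x))
\]
is a measured embedding into $\R\times X$.
\end{lemma}

\begin{proof}
By Fubini's theorem $\hat F$ pushes the product measure to an absolutely continuous one. By Remark \ref{re:pieces} it is then enough to prove that $\hat F$ is Lusin bi-Lipschitz. Applying Lusin's theorem to $x\mapsto F_\cdot(x)\in C([0,1],X)$, we may assume that $A$ is compact and $F$ is continuous.

For $k,L\in\N$ consider the tuples $(t,K_1,\dots,K_L)$ with the following properties: each $K_i\subset A$ is compact and nonempty, $F_t$ is $L$-bi-Lipschitz on each $K_i$, and $\mm(A\setminus\bigcup_iK_i)\le1/k$. The measure of a compact set is upper semicontinuous for the Hausdorff distance, so these tuples form a compact set. We can therefore select one of them in a Borel way for each $t$ in the projection of this set. For fixed $k$, every $t$ lies in the projection when $L$ is large.

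It follows that almost all of $[0,1]\times A$ is covered by countably many Borel sets $G$ such that, for some $L=L(G)$,
\begin{equation}\label{eq:slices}
F_t\text{ is $L$-bi-Lipschitz on }\{x:(t,x)\in G\}\text{ for every }t.
\end{equation}

Fix such a set $G$. For $M\in\N$ let $G_M$ be the set of $(t,x)\in G$ such that
\[
\begin{aligned}
\sfd(F_s(x),F_t(x))&\le M|s-t| &&\text{for all }s\in[0,1],\\
\LL^1\big(\{s\in[t-r,t+r]:(s,x)\notin G\}\big)&\le r/4&&\text{for all }r\le 1/M.
\end{aligned}
\]
The metric speed of an absolutely continuous curve is finite a.e. Together with Lebesgue's density theorem on the line, this shows that the Borel sets $G_M$ cover almost all of $G$.

Let $(t,x),(s,y)\in G_M$ with $0<r:=2|t-s|\le1/M$. The intervals of radius $r$ around $t$ and $s$ overlap in a set of length $3r/2$. Hence the overlap contains some $\tau$ with $(\tau,x),(\tau,y)\in G$, and
\[
\big|\sfd(F_t(x),F_s(y))-\sfd(F_\tau(x),F_\tau(y))\big|\le4M|t-s|.
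\]
If $t=s$ the same holds with $\tau=t$. By \eqref{eq:slices}, $\hat F$ is bi-Lipschitz on every subset of $G_M$ of diameter at most $1/(2M)$.
\end{proof}

\subsection{Composing flows}

The next notion is our substitute for \eqref{eq:second}.

\begin{definition}[Families]
Let $E,U\subset X$ be Borel and let $l\ge0$. An \emph{$l$-family from $E$ to $U$} is a map $\Phi:C\to U$, where $C\subset\R^l\times E$ is compact and has positive measure, such that:
\begin{itemize}
\item[a)] $\hat\Phi(p,x):=(p,\Phi(p,x))$ is a measured embedding of $C$ into $\R^l\times X$;
\item[b)] there is $\lambda>0$ with $\sfd(\Phi(p,x),\Phi(q,x))\ge\lambda|p-q|$ whenever $(p,x),(q,x)\in C$.
\end{itemize}
\end{definition}

\begin{lemma}[Adding a parameter]\label{le:add}
Let $\FF$ be a countable family of Lusin bi-Lipschitz flows of rank at least $j$ on $U$, and let $l<j$. If there is an $l$-family from $E$ to $U$, then there is an $(l+1)$-family from $E$ to $U$.
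\end{lemma}

\begin{proof}
Let $\Phi:C\to U$ be the $l$-family and let $\varphi$ be as in Definition \ref{def:rank}.

\medskip\noindent{\bf Choice of a transversal flow.}
The $j\times l$ matrix $D_p(\varphi\circ\Phi)$ exists a.e.\ on $C$. Since $l<j$ and $\hat\Phi$ is injective, there is a Borel map $\xi:\hat\Phi(C)\to\R^j\setminus\{0\}$ such that
\begin{equation}\label{eq:ann}
\xi(\hat\Phi(p,x))\cdot D_p(\varphi\circ\Phi)(p,x)=0\qquad\text{for a.e. }(p,x)\in C.
\end{equation}
For a set of $p$ of positive measure, the slice $\{y:(p,y)\in\hat\Phi(C)\}\subset U$ has positive measure. Apply Definition \ref{def:rank} to each such slice and to $\xi(p,\cdot)$.

There are only countably many flows, and Lemma \ref{le:joint} gives countably many compact pieces for each. By Fubini's theorem we can therefore find $F\in\FF$ and a compact set $D$, on which $\hat F$ is a measured embedding, such that the condition
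\begin{equation}\label{eq:transv}
\xi(p,F_t(z))\cdot\partial_t\varphi(F_t(z))\neq0
\end{equation}
holds on a subset of positive measure of the compact set
\[
\Sigma:=\{(t,p,z):\ (t,z)\in D,\ (p,F_t(z))\in\hat\Phi(C)\}.
\]

Send $(t,p,z)\in\Sigma$ to $(t,p,x)$, where $x$ is determined by $\Phi(p,x)=F_t(z)$. This map is a composition of measured embeddings. Call $C'$ its image, and write its inverse as $(t,p,x)\mapsto(t,p,\Psi(t,p,x))$. Then $\Psi$ satisfies (a), and
\begin{equation}\label{eq:Psi}
F_t(\Psi(t,p,x))=\Phi(p,x)\qquad\text{on }C'.
\end{equation}

Let $W$ be the set of $(t,p,x)\in C'$ with the following three properties, where $z:=\Psi(t,p,x)$:
\begin{itemize}
\item \eqref{eq:ann} holds at $(p,x)$;
\item \eqref{eq:transv} holds at $(t,p,z)$;
\item $t$ is a density point of $\{s:(s,z)\in D,\ F_s(z)\in U\}$.
\end{itemize}
The first and third properties hold a.e.\ on $C'$, so $W$ has positive measure.

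\medskip\noindent{\bf Nondegeneracy.}
We claim that at every $(t,p,x)\in W$ we have
\begin{equation}\label{eq:liminf}
\liminf_{\substack{(s,q)\to(t,p)\\ (s,q,x)\in C'}}\frac{\sfd(\Psi(s,q,x),\Psi(t,p,x))}{|s-t|+|q-p|}>0.
\end{equation}
Suppose not. Then there are $(t_k,p_k,x)\in C'$ with $0<\tau_k:=|t_k-t|+|p_k-p|\to0$ such that the points $z_k:=\Psi(t_k,p_k,x)$ satisfy $\sfd(z_k,z)=o(\tau_k)$.

By density we can choose $s_k=t_k+o(\tau_k)$ with $(s_k,z)\in D$. Since $F$ is Lipschitz on $D$, \eqref{eq:Psi} gives
\begin{equation}\label{eq:close}
\sfd(\Phi(p_k,x),F_{s_k}(z))=\sfd(F_{t_k}(z_k),F_{s_k}(z))=o(\tau_k).
\end{equation}
Put $y:=\Phi(p,x)=F_t(z)$ and $f:=\xi(p,y)\cdot\varphi$. By \eqref{eq:ann} and \eqref{eq:transv} there is $\alpha\ne0$ such that
\[
f(\Phi(p_k,x))-f(y)=o(\tau_k),\qquad f(F_{s_k}(z))-f(y)=\alpha(t_k-t)+o(\tau_k).
\]
Comparing these with \eqref{eq:close} we obtain $t_k-t=o(\tau_k)$. Then $\sfd(F_{s_k}(z),y)=o(\tau_k)$, and \eqref{eq:close} gives $\sfd(\Phi(p_k,x),y)=o(\tau_k)$. Property (b) of $\Phi$ now yields $|p_k-p|=o(\tau_k)$. This contradicts the definition of $\tau_k$ and proves the claim.

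By \eqref{eq:liminf} there are $\lambda>0$ and a subset of $W$ of positive measure at whose points the quotient in \eqref{eq:liminf} is at least $\lambda$ whenever its denominator is less than $\lambda$. Choose in this subset a compact set $C''$ of positive measure and sufficiently small diameter. Then $\Psi$ satisfies (b) on $C''$.

\medskip\noindent{\bf Return to $U$.}
By the third property of $W$ and Fubini's theorem, there is a single $s$ such that $(s,\Psi)\in D$ and $F_s\circ\Psi\in U$ on a subset of $C''$ of positive measure. The map $F_s$ is bi-Lipschitz on $\{z:(s,z)\in D\}$ and pushes $\mm$ to an absolutely continuous measure. By Remark \ref{re:pieces}, the restriction of $F_s\circ\Psi$ to a suitable compact set is an $(l+1)$-family from $E$ to $U$.
\end{proof}

\subsection{Main theorem}

For a single Lipschitz vector field on a Banach space, a bi-Lipschitz flow box was constructed in \cite{CB}. The following is a measurable version for several flows on a general space. The flows need not commute.

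\begin{theorem}[Flow box]\label{thm:box}
Let $(X,\sfd,\mm)$ be a metric measure space. Let $\FF$ be a countable family of Lusin bi-Lipschitz flows of rank at least $j$ on a Borel set $U$.

Then almost all of $U$ is covered by countably many compact sets $K$, each of which admits a measured embedding into a product
\[
(\R^j\times Z,\ \LL^j\times\nu).
\]
Here $Z\subset X$ is compact and $\nu$ is a probability measure on $Z$, both depending on $K$.
\end{theorem}

\begin{proof}
By exhaustion it is enough to find one such $K$ of positive measure inside a given compact set $E\subset U$ of positive measure. The identity of $E$ is a $0$-family. Applying Lemma \ref{le:add} $j$ times, we get a $j$-family $\Phi:C\to U$ with $C\subset\R^j\times E$.

Fix $x$ and apply \eqref{eq:md} to $\Phi(\cdot,x)$. By (b), at a.e.\ $p$ with $(p,x)\in C$ the differentials of the functions $\sfd(\Phi(\cdot,x),x_i)$ span $\R^j$. There are countably many $j$-tuples of indices. So for one of them the map $\psi:=(\sfd(\cdot,x_{i_1}),\dots,\sfd(\cdot,x_{i_j}))$ is such that $D_p(\psi\circ\Phi)$ is invertible on a subset of $C$ of positive measure.

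Let $g:\R^j\times X\to\R^j$ be an $L$-Lipschitz extension of $\psi\circ\Phi$. We shrink $C$, keeping it compact and of positive measure, so that for some $\delta>0$ it has diameter less than $\delta$ and
\[
|g(q,x)-g(p,x)|\ge\delta|q-p|\qquad\text{for all }(p,x)\in C\text{ and all }q\text{ with }|q-p|<\delta.
\]
Then for $(p,x),(q,y)\in C$ we have
\[
\delta|q-p|\le|g(q,y)-g(p,x)|+L\,\sfd(x,y).
\]
Hence $S(p,x):=(g(p,x),x)$ is bi-Lipschitz on $C$. By Fubini's theorem it pushes the product measure on $C$ to an absolutely continuous one. After shrinking $C$ once more, $S$ is a measured embedding.

Consequently $T:=\hat\Phi\circ S^{-1}$ is a measured embedding of $S(C)$ with image $\hat\Phi(C)$. By construction,
\begin{equation}\label{eq:level}
T(c,x)=(p,y)\qquad\Longrightarrow\qquad\psi(y)=c.
\end{equation}
For $c\in\R^j$ put
\[
K_c:=\{x:(c,x)\in S(C)\}\subset E,\qquad Z_c:=\Phi(C)\cap\psi^{-1}(c),\qquad T_c:=T(c,\cdot).
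\]
By \eqref{eq:level}, $T_c$ is a bi-Lipschitz map of $K_c$ onto $\hat\Phi(C)\cap(\R^j\times Z_c)$.

It remains to compare the measures. Disintegrate $\mm|_{\Phi(C)}=\int\nu_c\,\d\kappa(c)$ with respect to $\psi$, so that $\nu_c$ is a probability measure on $Z_c$ for $\kappa$-a.e.\ $c$. The image under $T$ of the product measure on $S(C)$ is $\theta\,(\LL^j\times\mm)$, where $\theta$ is Borel, positive and finite on $\hat\Phi(C)$, and zero elsewhere. Therefore
\[
\int(T_c)_\sharp(\mm|_{K_c})\,\d c=\int\theta\,(\LL^j\times\nu_c)\,\d\kappa(c).
\]
Up to normalization, both sides are disintegrations of the same finite measure with respect to $(p,y)\mapsto\psi(y)$. By uniqueness, for a.e.\ $c$ with $\mm(K_c)>0$ the measure $(T_c)_\sharp(\mm|_{K_c})$ is a positive multiple of $\theta\,(\LL^j\times\nu_c)$. For any such $c$ the map $T_c$ is the required measured embedding.
\end{proof}

\subsection{Rectifiability in a chart}

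Nothing can be said about $Z$ in general, as translations on an arbitrary product $\R^j\times Z$ show. In a chart of dimension $j$ this factor disappears.

\begin{theorem}\label{thm:rect}
Let $(X,\sfd,\mm)$ be a metric measure space and let $(U,\varphi)$ be a chart of dimension $n$. Assume that some countable family of Lusin bi-Lipschitz flows has rank at least $n$ on $U$.

Then $U$ is $n$-rectifiable.
\end{theorem}

\begin{proof}
Let $K\subset U$ be one of the sets given by Theorem \ref{thm:box}. We identify it with its image in $\R^n\times Z$, and in this proof $\sfd$ denotes the equivalent product distance on $K$. We write points as $x=(a,z)$ and put $K_z:=\{a:(a,z)\in K\}$.

The part of $K$ lying over the atoms of $\nu$ is $n$-rectifiable. We must show that the rest is negligible.

\medskip\noindent{\bf The coordinate $a$ is a chart.}
For a.e.\ $x=(a,z)\in K$ the point $a$ has density one in $K_z$, and \eqref{eq:diff} gives an $n\times n$ matrix $\d a(x)$ with
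\[
a(y)-a(x)=\d a(x)(\varphi(y)-\varphi(x))+o(\sfd(x,y)),\qquad K\ni y\to x.
\]
Letting $y$ vary in $K_z\times\{z\}$, we see that $\d a(x)$ is onto, and hence invertible. So every Lipschitz $f:K\to\R$ satisfies, for a.e.\ $x$ and some $\ell\in\R^n$,
\begin{equation}\label{eq:diffa}
f(y)-f(x)=\ell\cdot(a(y)-a(x))+o(\sfd(x,y)),\qquad K\ni y\to x.
\end{equation}
If $f$ depends only on $z$, the same choice of $y$ gives $\ell=0$. For such $f$ we thus have $\lip(f)=0$ a.e.\ on $K$.

\medskip\noindent{\bf A lacunary sum.}
Suppose that the part of $K$ lying over the complement of the atoms has positive measure. By Lusin's theorem we can replace $Z$ by a compact subset, and $K$ by the part above it, so that:
\begin{itemize}
\item $K$ has positive measure and $\nu$ has no atoms;
\item the map $z\mapsto\chi_{K_z}\in L^1(\R^n)$ is uniformly continuous.
\end{itemize}
Let $\mu$ be the normalized restriction of $\LL^n\times\nu$ to $K$.

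Put $\eps_1:=1$, and assume that $\eps_k$ has been defined. Choose a finite $\eps_k$-dense set $N_k\subset Z$ and a Borel nearest point map $q_k:Z\to N_k$. By uniform continuity we can take $N_k$ so dense that
\[
\mu\big(\{(a,z)\in K:(a,q_k(z))\notin K\}\big)<4^{-k}.
\]
The function $f_k(a,z):=\sfd(z,N_k)$ is $1$-Lipschitz and takes values in $[0,\eps_k]$. It is positive a.e.\ because $\nu$ has no atoms, and $\lip(f_k)=0$ a.e.

Hence there are $\delta_k\in(0,\eps_k]$ and a Borel set $S_k$ with $\mu(S_k)\ge1-2\cdot4^{-k}$ such that every $x=(a,z)\in S_k$ satisfies
\begin{equation}\label{eq:Sk}
\begin{gathered}
(a,q_k(z))\in K,\qquad f_k(x)\ge\delta_k,\\
|f_k(y)-f_k(x)|\le4^{-k}\sfd(x,y)\quad\text{for all }y\in K\text{ with }\sfd(x,y)\le\delta_k.
\end{gathered}
\end{equation}
Put $\eps_{k+1}:=\delta_k/4$ and continue.

Let $f:=\sum_kf_k$ and $S:=\bigcap_kS_k$, so that $\mu(S)\ge1/3$. Set $\delta_0:=\infty$. Take $x\in S$ and $y\in K$ with $\delta_k\le\sfd(x,y)\le\delta_{k-1}$. We use \eqref{eq:Sk} for $i<k$, and the bound $0\le f_i\le4^{k-i}\delta_k$ for $i>k$, to get
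\begin{equation}\label{eq:others}
\sum_{i\ne k}|f_i(y)-f_i(x)|\le\frac13\sfd(x,y)+\frac13\delta_k\le\frac23\sfd(x,y).
\end{equation}
In particular
\begin{equation}\label{eq:two}
|f(y)-f(x)|\le2\sfd(x,y)\qquad\text{for all }x\in S,\ y\in K.
\end{equation}

Now let $x=(a,z)\in S$ and put $y_k:=(a,q_k(z))\in K$. Then $f_k(y_k)=0$ and $\sfd(x,y_k)=f_k(x)\in[\delta_k,\eps_k]$. So $y_k\to x$, and \eqref{eq:others} gives
\begin{equation}\label{eq:witness}
|f(y_k)-f(x)|\ge\frac13\sfd(x,y_k)>0.
\end{equation}

\medskip\noindent{\bf Conclusion.}
As in Mal\'y's proof of Stepanov's theorem \cite{Maly}, consider the Lipschitz functions
\[
f^+(y):=\inf_{x\in S}\big(f(x)+2\sfd(x,y)\big),\qquad f^-(y):=\sup_{x\in S}\big(f(x)-2\sfd(x,y)\big).
\]
By \eqref{eq:two} we have $f^-\le f\le f^+$ on $K$, with equality on $S$. Pick $x\in S$ at which both $f^+$ and $f^-$ satisfy \eqref{eq:diffa}. Since $a(y_k)=a(x)$, we have $f^\pm(y_k)-f(x)=o(\sfd(x,y_k))$. The same then holds for $f$, which contradicts \eqref{eq:witness}.
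\end{proof}

\begin{remark}
After Lemma \ref{le:joint}, the proofs use a flow only through its restrictions to the compact sets $D$. So both theorems remain true for maps $F$ defined only on a compact set $D\subset[0,1]\times X$, provided $\hat F$ is a measured embedding. With such partial flows the hypothesis of Theorem \ref{thm:rect} is also necessary, piece by piece: on a set which embeds in $\R^n$, the translations along the coordinate axes have rank $n$.
\end{remark}

\section{Flows which are Lipschitz only forward in time}

\subsection{Semiflows and their velocities}

Convexity gives upper bounds on the distance between trajectories, but usually no lower bounds. To treat this situation we restrict to autonomous flows with bounded speed and bounded compression.

\begin{definition}[Semiflows]
A \emph{semiflow} is a Borel map $F:[0,\infty)\times X\to X$ such that:
\begin{itemize}
\item[i)] $F_0$ is the identity a.e., and $F_{t+s}=F_s\circ F_t$ a.e.\ for all $s,t\ge0$;
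\item[ii)] for every bounded Borel set $B$ there is $C$ such that $t\mapsto F_t(x)$ is $C$-Lipschitz on $[0,1]$ for a.e.\ $x\in B$, and $(F_t)_\sharp(\mm|_B)\le C\mm$ for all $t\in[0,1]$.
\end{itemize}
It is \emph{Lusin-Lipschitz} if almost all of $X$ is covered by countably many Borel sets $K$ such that $F$ is Lipschitz on $[0,1]\times K$.
\end{definition}

Given a Lipschitz map $\varphi:X\to\R^n$, we define the velocity of $F$ componentwise by
\[
b\varphi(x):=\limsup_{k\to\infty}k\big(\varphi(F_{1/k}(x))-\varphi(x)\big).
\]
It is Borel and essentially bounded on bounded sets. By (i) and Fubini's theorem, for a.e.\ $x$ we have
\begin{equation}\label{eq:ode}
\varphi(F_t(x))-\varphi(x)=\int_0^tb\varphi(F_s(x))\,\d s\qquad\text{for all }t\in[0,1].
\end{equation}

\subsection{The result}

\begin{theorem}\label{thm:forward}
Let $X$ be a PI space and let $(U,\varphi)$ be a chart of dimension $n$. Let $F^i$, $i\in\N$, be Lusin-Lipschitz semiflows with velocities $b_i$. Assume that for a.e.\ $x\in U$
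\begin{equation}\label{eq:positive}
\sup_i\ \xi\cdot b_i\varphi(x)>0\qquad\text{for every }\xi\in\R^n\setminus\{0\}.
\end{equation}
Then $\varphi$ is Lusin bi-Lipschitz on $U$, and $U$ is $n$-rectifiable.
\end{theorem}

\begin{proof}
Almost every $x\in U$ has the following properties:
\begin{itemize}
\item it satisfies \eqref{eq:positive} and is a density point of $U$;
\item it is a Lebesgue point of every $b_i\varphi$;
\item for every $i$ it is a density point of a Borel set $K_i$ such that $F^i$ is Lipschitz on $[0,1]\times K_i$ and $F^i_0$ is the identity on $K_i$.
\end{itemize}
We shall prove that at such a point
\begin{equation}\label{eq:goal}
\liminf_{y\to x}\frac{|\varphi(y)-\varphi(x)|}{\sfd(x,y)}>0.
\end{equation}
This suffices. Indeed, \eqref{eq:goal} then holds uniformly on each of countably many sets covering almost all of $U$, and $\varphi$ is bi-Lipschitz on their subsets of small diameter. Rectifiability follows from (P3) and Remark \ref{re:pieces}.

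Assume that \eqref{eq:goal} fails, and normalize $\varphi(x)=0$. Then for a sequence of radii $r\downarrow0$ there are points $x_r$ with
\[
\sfd(x,x_r)=r,\qquad\varphi(x_r)=o(r).
\]
All limits below are taken along this sequence. The constants $C$ depend neither on $r$ nor on the parameter $\delta$ introduced later.

\medskip\noindent{\bf A Lipschitz family of discs.}
Put $w_i:=b_i\varphi(x)$. By \eqref{eq:positive} and the compactness of the sphere, finitely many vectors $w_1,\dots,w_M$ generate $\R^n$ as a convex cone. Write the coordinate vectors and their opposites as nonnegative combinations of the $w_i$, and extend linearly on each orthant. This gives a Lipschitz map $\tau:\R^n\to[0,\infty)^M$ with
\[
\tau(0)=0,\qquad\sum_i\tau_i(v)w_i=v\quad\text{for all }v\in\R^n.
\]
For $v\in\R^n$ and $y\in X$ put
\[
y_0:=y,\qquad y_i:=F^i_{\tau_i(v)}(y_{i-1}),\qquad\Phi(v,y):=y_M.
\]

Let $B:=B_{\Lambda r}(x)$. We fix $\Lambda$ so large that, for small $r$, the ball $B$ contains both the curves given by (P2) for points of $B_{2r}(x)$ and twice the enlarged ball in the Poincar\'e inequality for $B_{2r}(x)$. Let $Q\subset\R^n$ be the closed ball of radius $(\Lambda\Lip(\varphi)+2)r$ around the origin.

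Put $\eta:=\sfd(x,\cdot)$. Let $U'\subset U$ be a Borel set of full measure on which $\eta$ satisfies \eqref{eq:diff}. Define the Borel set
\[
G:=\{(v,y)\in Q\times2B:\ y_{i-1}\in K_i\text{ for }i=1,\dots,M,\ \text{ and }\ y_M\in U'\}.
\]
On $G$ the map $\Phi$ is $C$-Lipschitz and satisfies $\sfd(\Phi(v,y),y)\le C|v|$.

For $v\in Q$ and $0\le s\le\tau_i(v)$, the map $y\mapsto F^i_s(y_{i-1})$ pushes $\mm|_{2B}$ to a measure bounded by $C\mm|_{B_{Cr}(x)}$. By the choice of $x$, the doubling property and \eqref{eq:ode}, it follows that, uniformly in $v\in Q$,
\begin{equation}\label{eq:bad}
\begin{gathered}
\mm\big(\{y\in2B:(v,y)\notin G\}\big)=o(1)\,\mm(B),\\
\int_{2B}|\varphi(\Phi(v,y))-\varphi(y)-v|\,\d\mm(y)=o(r)\,\mm(B).
\end{gathered}
\end{equation}

Let $h:Q\times2B\to\R$ and $g:Q\times2B\to\R^n$ be $C$-Lipschitz maps which agree on $G$ with $\eta\circ\Phi$ and $\varphi\circ\Phi$ respectively.

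Fix $\eps\in(0,1)$. A ball of radius $\eps r$ centred in $B$ has measure at least $c(\eps)\mm(B)$. By \eqref{eq:bad}, for small $r$ and any $v\in Q$, such a ball contains a point $y'$ with $(v,y')\in G$ and $|g(v,y')-\varphi(y')-v|\le\eps r$. Since $\eps$ is arbitrary, we obtain, uniformly on $Q\times B$,
\begin{equation}\label{eq:unif}
g(v,y)=\varphi(y)+v+o(r),\qquad|h(v,y)-\eta(y)|\le C|v|+o(r).
\end{equation}

\medskip\noindent{\bf A function which separates $x$ from $x_r$.}
Fix $\delta\in(0,1/2)$. Let $\rho$ be a smooth probability density on $\R^n$ with support in $\{|w|\le\delta r\}$ and with $\rho\le C(\delta r)^{-n}$. For $y\in B$ define
\[
u(y):=\int_Qh(v,y)\,\rho(g(v,y))\det D_vg(v,y)\,\d v.
\]
For small $r$ the errors in \eqref{eq:unif} are at most $\delta r$. Then on $\partial Q$ the linear homotopy from $g(\cdot,y)$ to $v\mapsto\varphi(y)+v$ avoids the support of $\rho$. The degree formula gives
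\[
\int_Q\rho(g)\det D_vg\,\d v=1.
\]

If $y\in\{x,x_r\}$ and $r$ is small, then $|\varphi(y)|\le\delta r$, so the integrand vanishes unless $|v|\le3\delta r$. For these two points \eqref{eq:unif} yields
\[
|u(y)-\eta(y)|\le C\delta r\cdot(\delta r)^{-n}\cdot(3\delta r)^n\le C\delta r.
\]
Recall that $\eta(x)=0$ and $\eta(x_r)=r$. We now fix $\delta$ so small that, for all small $r$,
\begin{equation}\label{eq:sep}
u(x_r)-u(x)\ge r/2.
\end{equation}

\medskip\noindent{\bf The function is almost constant.}
Let $\gamma:[0,\ell]\to B$ be a $1$-Lipschitz curve, and put $\Theta(v,s):=(h,g)(v,\gamma_s)\in\R^{1+n}$. We apply Stokes' theorem to the Lipschitz map $\Theta$ on $Q\times[0,\ell]$ and to the form
\[
\omega:=w_0\,\rho(w_1,\dots,w_n)\,\d w_1\wedge\cdots\wedge\d w_n,\qquad\d\omega=\rho\,\d w_0\wedge\cdots\wedge\d w_n.
\]
The lateral boundary does not contribute, because $\rho(g)=0$ there. Thus
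\[
|u(\gamma_\ell)-u(\gamma_0)|\le\int_0^\ell\!\!\int_Q\rho(g)\,|\det D\Theta|\,\d v\,\d s.
\]

Consider a density point $(v,s)$ of the set $\{(v,s):(v,\gamma_s)\in G\}$ which belongs to this set and at which $\Theta$ is differentiable. On this set $\Theta$ is the composition of $(\eta,\varphi)$ with a Lipschitz map into $U'$. By \eqref{eq:diff}, the first row of $D\Theta(v,s)$ is then a linear combination of the others. So $\det D\Theta(v,s)=0$.

It follows that
\[
\beta(y):=C(\delta r)^{-n}\,\LL^n\big(\{v\in Q:(v,y)\notin G\}\big)
\]
is an upper gradient of $u$ in $B$. We have $\beta\le C\delta^{-n}$. By (P2), $u$ is therefore locally Lipschitz on $B$ and $C\delta^{-n}$-Lipschitz on $B_{2r}(x)$.

By \eqref{eq:bad} the mean of $\beta$ on $B$ tends to zero, and so does the mean of $\beta^q$. The Poincar\'e inequality shows that the mean oscillation of $u$ on $B_{2r}(x)$ is $o(r)$. Together with the Lipschitz bound and the doubling property, this gives $u(x_r)-u(x)=o(r)$, which contradicts \eqref{eq:sep}.
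\end{proof}

\section{Two examples}

We apply the results to flows of vector fields and to geodesics.

Let $(U,\varphi)$ be a chart. By the \emph{flow of a vector field} $b$ we mean a Borel map $F:\R\times X\to X$ with these properties:
\begin{itemize}
\item for all $s,t$ we have $F_{t+s}=F_s\circ F_t$ a.e.\ and $(F_t)_\sharp\mm\ll\mm$;
\item for a.e.\ $x$ the trajectory $t\mapsto F_t(x)$ is locally absolutely continuous, starts at $x$, and satisfies \eqref{eq:ode} for a Borel map $b\varphi:X\to\R^n$.
\end{itemize}
The regular Lagrangian flows of \cite{AT}, for autonomous fields with bounded divergence, are of this kind.

\begin{proposition}[Converse of the Crippa--De Lellis estimate]\label{prop:cdl}
Let $(U,\varphi)$ be a chart of dimension $n$, and let $F^1,\dots,F^n$ be the flows of vector fields $b_1,\dots,b_n$. Assume that each map $F^i_t$ is Lusin-Lipschitz.

Then the set of $x\in U$ at which $b_1\varphi(x),\dots,b_n\varphi(x)$ are linearly independent is $n$-rectifiable.
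\end{proposition}

\begin{proof}
Since $F^i_{-t}$ inverts $F^i_t$ a.e., each $F^i_t$ is Lusin bi-Lipschitz and $(F^i_t)_\sharp\mm$ has the same null sets as $\mm$.

Let $E$ be a subset of positive measure of the set in the statement, and let $\xi:E\to\R^n\setminus\{0\}$ be Borel. For some $i$ we have $\xi\cdot b_i\varphi\ne0$ on a subset of $E$ of positive measure. The preimage of this subset under $F^i$ has positive measure. By \eqref{eq:ode} the flows thus have rank at least $n$, and Theorem \ref{thm:rect} applies.
\end{proof}

\begin{remark}
The hypotheses cannot be dropped.
\begin{itemize}
\item[i)] Well-posedness and H\"older regularity are not enough. In the Heisenberg group the two horizontal left invariant fields span the tangent bundle. Their flows are unique, preserve the measure and are locally $\frac12$-H\"older. Yet the group is purely $2$-unrectifiable \cite{AK}.
\item[ii)] The chart cannot be replaced by Sobolev calculus alone. On $\R\times(\R,|\cdot|^{1/2})$ all rectifiable curves are horizontal, so an isometric flow moves in the only direction that Sobolev functions see. The space is doubling but not rectifiable.
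\end{itemize}
\end{remark}

The results also show that some spaces carry no regular flows at all. Let $X$ be a PI space whose charts have dimension one and which is Ahlfors regular of dimension greater than one, such as a Laakso space \cite{Laakso,CK}. Then almost every trajectory of a Lusin bi-Lipschitz flow on $X$ is constant. Otherwise some distance function would have nonzero derivative along the flow on a set of positive measure. The flow would then have rank at least one on a set of positive measure, and Theorem \ref{thm:rect} would produce a $1$-rectifiable set of positive measure.

\bigskip

Our second example is given by geodesics. Let $X$ be an $\MCP(K,N)$ space in the sense of Ohta \cite{Ohta}, with $1<N<\infty$, which has full support and is not a point. Then $X$ is proper and geodesic, and it is a PI space by \cite[Theorem 1.3]{EB}. We assume that
\begin{equation}\label{eq:unique}
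\text{for every $y\in X$, almost every $x$ is joined to $y$ by a unique geodesic.}
\end{equation}
Select in a Borel way a constant speed geodesic $\gamma_{y,x}:[0,1]\to X$ from $y$ to $x$. The \emph{contraction towards $y$} is
\[
F^y_t(x):=\gamma_{y,x}(e^{-t}),\qquad t\ge0.
\]
Under \eqref{eq:unique}, the measure contraction property gives for every bounded Borel set $B$ a constant $C$ such that
\begin{equation}\label{eq:mcp}
(F^y_t)_\sharp(\mm|_B)\le Ce^{Nt}\mm\qquad\text{for all }y\in B,\ t\ge0.
\end{equation}
Every subarc of a unique geodesic is itself a unique geodesic. Hence $F^y$ is a semiflow, and \eqref{eq:ode} holds for all $t\ge0$. Its velocity $b_y$ satisfies $|b_y\varphi|\le C\,\sfd(\cdot,y)$, with $C$ depending only on $\varphi$.

\begin{theorem}[Geodesics]\label{thm:mcp}
Let $X$ be an $\MCP(K,N)$ space satisfying \eqref{eq:unique}. Assume that the semiflow $F^y$ is Lusin-Lipschitz for a.e.\ $y$.

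Then there is an integer $n$ such that $X$ is $n$-rectifiable.
\end{theorem}

\begin{proof}
Let $Y$ be a countable dense set of points $y$ for which $F^y$ is Lusin-Lipschitz.

\medskip\noindent{\bf Rectifiability.}
Let $(U,\varphi)$ be a chart. We check \eqref{eq:positive} for the semiflows $F^y$ with $y\in Y$. If it fails, measurable selection gives a Borel set $E\subset U$ of positive measure and a Borel field $\xi$ of unit vectors on $E$ such that
\[
\xi\cdot b_y\varphi\le0\quad\text{on }E,\qquad\text{for all }y\in Y.
\]
Choose a density point $x_0\in E$ at which $\xi$ is approximately continuous and \eqref{eq:nondeg} holds. Put $f:=\xi(x_0)\cdot\varphi$ and write $B_r:=B_r(x_0)$.

Let $\sigma:=|\xi-\xi(x_0)|$ on $E$ and $\sigma:=1$ elsewhere. Then the mean of $\sigma$ on $B_r$ tends to zero with $r$, and
\[
\xi(x_0)\cdot b_y\varphi\le C\sigma\,\sfd(\cdot,y)\qquad\text{for all }y\in Y.
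\]
Fix $T>0$ and let $y\in Y\cap B_r$. The trajectories of $F^y$ which start in $B_r$ stay in $B_{3r}$. At time $T$ they are within $2re^{-T}$ of $y$. By \eqref{eq:ode} and \eqref{eq:mcp},
\[
\int_{B_r}(f(y)-f)\,\d\mm\le Cre^{-T}\mm(B_r)+CrTe^{NT}\int_{B_{3r}}\sigma\,\d\mm.
\]
Take the supremum over $y$, let $r\to0$, and then let $T\to\infty$. We find that the nonnegative function $\sup_{B_r}f-f$ has mean $o(r)$ on $B_r$. Since $f$ is Lipschitz and $\mm$ is doubling, this function is $o(r)$ uniformly on $B_{r/2}$. Hence $\lip(f)(x_0)=0$, contradicting \eqref{eq:nondeg}.

By Theorem \ref{thm:forward} and (P1), almost all of $X$ is covered by Borel sets $R_n$, $n\geq1$, where $R_n$ is $n$-rectifiable.

\medskip\noindent{\bf Constancy of the dimension.}
As in \cite{CN,BS}, we carry one of these sets into another by a flow. Let $A\subset R_n$ and $B\subset R_k$ be bounded Borel sets of positive measure.

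For every $x\in A$ the maps $F^x_t$ converge to the identity uniformly on $B$ as $t\to0$, and they satisfy \eqref{eq:mcp}. Approximating $\chi_B$ in $L^1$ by continuous functions, we get
\[
\mm(\{y\in B:F^x_t(y)\in B\})\to\mm(B).
\]
So for some $t>0$ the set of pairs $(x,y)\in A\times B$ with $F^x_t(y)\in B$ has positive measure. By \eqref{eq:unique}, almost every pair satisfies $F^x_t(y)=F^y_s(x)$, where $e^{-s}=1-e^{-t}$.

By Fubini's theorem there is then $y$ such that $F^y$ is Lusin-Lipschitz and $F^y_s$ maps a subset of $A$ of positive measure into $B$. The map $F^y_s$ is Lusin-Lipschitz, by the semigroup law and \eqref{eq:mcp}. It also sends compact sets of positive measure to sets of positive measure, again by \eqref{eq:mcp}.

Thus a subset of $B$ of positive measure is a Lipschitz image of a subset of $\R^n$. Since $\mm|_B\ll\mathcal H^k$, we conclude that $k\le n$. Exchanging $A$ and $B$ gives $k=n$.
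\end{proof}

Recall that a geodesic space is \emph{Busemann convex} if the distance between any two constant speed geodesics is a convex function of time. In such a space geodesics are unique and
\[
\sfd(F^y_t(x),F^y_t(x'))\le e^{-t}\,\sfd(x,x').
\]
So Theorem \ref{thm:mcp} applies.

\begin{corollary}
Every Busemann convex $\MCP(K,N)$ space is $n$-rectifiable for some integer $n$.
\end{corollary}

\end{document}
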